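\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\O}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\bX}{\overline X}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\FEt}{\operatorname{F\acute Et}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}
\title[Finite generation with bounded ramification]{Fundamental groups of proper rigid spaces: finite generation with bounded wild ramification}
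\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is an open question whether the \'etale fundamental group of a smooth proper rigid space $X$ over $\mathbb C_p$ is topologically finitely generated. We prove that every quotient with bounded wild ramification is, with no algebraicity or projectivity assumption on $X$ or on its reduction. Consequently, for any proper rigid space, the number of generators of a finite quotient of the fundamental group is bounded in terms of the Frattini length of its Sylow $p$-subgroups. Since $X$ need not contain any curves, we prove a Lefschetz theorem for ``Frobenius curves'', which are glued from curves over the tilt along Frobenius maps. We control their covers by descending to the Fargues--Fontaine curve.
\end{abstract}
\maketitle

\section{Introduction}
Fix a complete algebraically closed field $K$ over $\Q_p$ and a connected proper rigid space $X$ over $K$. The objects on the Betti side of $p$-adic non-abelian Hodge theory are the representations of the \'etale fundamental group $\pi_1(X)$. When constructing their moduli space, Heuer asks whether $\pi_1(X)$ is topologically finitely generated \cite[\S8.6]{Heu}. For algebraic $X$ this is a theorem of Grothendieck \cite[X.2.9]{SGA1}, proved by restricting to a curve. That method is not available in general: a simple non-algebraic abeloid variety contains no curves at all.

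Scholze proved that the \'etale cohomology of a smooth proper $X$ is finite \cite{Sch13}. Achinger, H\"ubner, Lara and Stix recently proved that the \emph{tame} fundamental group is finitely generated \cite{AHLS}. They record the expectation that the same holds for $\pi_1(X)$, and identify wild ramification along the special fibre as the obstacle. The aim of this article is to prove finite generation for arbitrarily large, but bounded, wild ramification.

\subsection{Covers with bounded ramification}
We measure ramification by neighbourhoods of the diagonal, in the spirit of Abbes--Saito \cite{AS}.

\begin{Definition}\label{d:bounded}
Let $X$ be smooth. A set $\mathcal T$ of torsors on $X$ under finite groups has \textbf{bounded ramification} if there is an open neighbourhood $N\subseteq X\times X$ of the diagonal such that, for every $T\in\mathcal T$, the identity on the diagonal extends to an isomorphism of torsors $p_1^*T\cong p_2^*T$ over $N$.
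\end{Definition}

Informally, all $T\in \mathcal T$ split over all balls of one fixed radius. The groups and their orders are unrestricted. The set of all tame covers is an example, and so is the set of all covers of degree at most $n$ (Lemma~\ref{l:inertia}). Our main result is:

\begin{Theorem}\label{t:main}
Let $X$ be a connected smooth proper rigid space over $K$, and let $\mathcal T$ be a set of finite Galois covers of $X$ with bounded ramification. Then the Galois group of the compositum of $\mathcal T$ is topologically finitely generated.
\end{Theorem}

In contrast to the tame case, properness is essential here, as the $\Z/p$-covers of the closed unit disc show.

\subsection{Application: finite quotients and representations}
Theorem~\ref{t:main} has a consequence that mentions neither ramification nor smoothness. For a finite group $G$, let $O_p(G)$ be its largest normal $p$-subgroup. Let $\lambda(G)$ be the Frattini length of a Sylow $p$-subgroup $P$, that is, the least $n$ with $\Phi^n(P)=1$, where $\Phi(P)=P^p[P,P]$. The class of groups with $\lambda(G/O_p(G))\le n$ is closed under subgroups, quotients and finite products. Let $\pi_1^{(n)}(X)$ be the limit of the finite quotients of $\pi_1(X)$ in this class, so that
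\[\pi_1(X)=\textstyle\varprojlim_n\pi_1^{(n)}(X).\]

\begin{Theorem}\label{t:frattini}
For every connected proper rigid space $X$ over $K$ and every $n$, the group $\pi_1^{(n)}(X)$ is topologically finitely generated.
\end{Theorem}

\begin{Corollary}\label{c:reps}
Let $X$ be a connected proper rigid space over $K$.
\begin{enumerate}
\item $X$ has only finitely many finite \'etale covers of each degree.
\item All continuous representations $\pi_1(X)\to\GL_n(L)$, where $L$ is a complete extension of $\Q_p$ or a discrete field of characteristic $p$, factor through the single finitely generated group $\pi_1^{(n)}(X)$.
\item If $X$ is smooth and $H$ is reductive, then the continuous $H$-representation variety of $\pi_1(X)$ is a rigid space, and the Hitchin--Hodge--Tate morphism of \cite[\S8.7]{Heu} is a morphism of rigid spaces.
\end{enumerate}
\end{Corollary}

\subsection{Frobenius curves}
Covers with bounded ramification descend to the quotient $\bX$ of $X$ by the relation of being close. It therefore suffices to find curves in $X$ approximately. Using properness, we find finitely many non-compact curves which see all of the monodromy, and whose ends run, up to a small error and a finite cover, into the interiors of these same curves. In general they cannot be glued to a compact curve, because several sheets arrive at an annulus from which only one sheet leaves.

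The main idea is to remove this imbalance after tilting. In characteristic $p$, the \'etale map $w\mapsto w^p+\eta w$ of degree $p$ is close to Frobenius when $\eta$ is small, and Frobenius is an isomorphism of diamonds. So $p$ sheets can be turned into one. The result is a compact one-dimensional diamond over $K^\flat$ mapping to $\bX$, which we call a Frobenius curve. We realise it as a branched cover of $\D^*/\varphi$, the punctured open disc modulo Frobenius.

The fundamental group of $\D^*/\varphi$ is itself not finitely generated. Here we use bounded ramification a second time, to descend from $\D^*/\varphi$ to the Fargues--Fontaine curve of a cyclotomic field. Punctured Fargues--Fontaine curves do have finitely generated fundamental groups, as we show in \S\ref{s:FF}.

\subsection{Relation to previous works, and outlook}
For smooth proper spaces over $K$, Theorem~\ref{t:main} contains the finite generation theorem of \cite{AHLS}. That theorem applies more generally to quasi-compact quasi-separated spaces, and is proved by logarithmic geometry, which we do not use.

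The relation between $\D^*/\varphi$ and the Fargues--Fontaine curve is due to Weinstein \cite{Wei}, following a suggestion of Scholze. The curves in \S\ref{s:construction} are modelled on Bishop's special polyhedra and Poletsky's discs in complex analysis. The count in \S\ref{s:count} uses the character formula of Frobenius and Mednykh, organised as in Dijkgraaf--Witten theory. The appendix follows the method of Gasch\"utz and Dalla Volta--Lucchini, and cites two results that depend on the classification of finite simple groups.

We do not settle the finite generation of $\pi_1(X)$ itself. Our bound for the number of generators of $\pi_1^{(n)}(X)$ depends on $n$, and what remains of Heuer's question is whether it can be chosen independently of $n$.

\section*{Setup, conventions and notation}
We identify analytic adic spaces with their diamonds. This preserves \'etale sites, and finite \'etale covers satisfy $v$-descent \cite[Lemma 15.6, Proposition 9.7]{Sch17}. For topological arguments on curves we use Berkovich spaces. We write $\B^d(\rho)$ for the closed polydisc of radius $\rho$, and $\B^d=\B^d(1)$.

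Torsors are always torsors under finite constant groups. The monodromy group of a torsor over a connected space is the stabiliser of one of its components. A profinite group is called finitely generated if it is so topologically. It is generated by $c$ elements as soon as all its finite quotients are.

\section{Bounded ramification}
In this section $X$ is connected, smooth and proper of dimension $d$.

\subsection{Descent to the quotient by a tube}
Fix a formal model of $X$, and let $\cR_m\subseteq X\times X$ be the space of pairs that agree modulo $p^m$. These are quasi-compact open equivalence relations whose intersection is the diagonal. By compactness of the constructible topology, they are cofinal among its open neighbourhoods.

Fix also a finite cover of $X$ by affinoids $V$ with \'etale maps to $\B^d$. For small $\delta$, the coordinates identify $V\times\B^d(\delta)$ with a neighbourhood $N_V(\delta)$ of the diagonal in $V\times X$. The systems $N_V(\delta)$ and $\cR_m\cap(V\times X)$ are mutually cofinal. Hence:
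\begin{itemize}
\item[(T)] For every $m$ there is $m'$ such that the $\cR_{m'}$-class of any geometric point lies in a polydisc which is contained in its $\cR_m$-class.
\end{itemize}

\begin{Lemma}\label{l:descent}
If $\mathcal T$ has bounded ramification, there is an open equivalence relation $\cR$ on $X$ such that every component of a finite product of members of $\mathcal T$ descends to a torsor on the $v$-sheaf $\bX:=X/\cR$.
\end{Lemma}
\begin{proof}
Choose $\cR_m\subseteq N$ and take $\cR=\cR_{m'}$ as in (T). For a polydisc $B$ as in (T) we have $B\times B\subseteq N$. The given isomorphisms satisfy the cocycle condition on $B^3$, since $B^3$ is connected and they do so on the diagonal. For the same reason they preserve the components of any finite product.
\end{proof}

\subsection{Bounds in terms of inertia}
The following is a form of Dwork's transfer principle. Let $\Sigma$ be the finite set of Shilov points of the affinoids $V$. Their value group $|K^\times|$ is divisible, so their inertia groups are pro-$p$.

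\begin{Lemma}\label{l:inertia}
The torsors on $X$ whose inertia groups at the points of $\Sigma$ have Frattini length at most $n$ have bounded ramification. In particular, this applies to the torsors under all groups $G$ with $\lambda(G)\le n$.
\end{Lemma}
\begin{proof}
Choose $\delta$ such that $|p_2^*f-p_1^*f|\le|p|$ on $N_V(\delta)$ for all $f\in\O^\circ(V)$. Let $\eta$ be a Shilov point of $V$, let $L$ be a completed algebraic closure of its residue field $\mathcal H(\eta)$, and let $B=\B^d_L(\delta)$ be the corresponding fibre of $p_1$. Then $p_2\colon B\to V$ factors through $\eta$, and on residue fields it induces the constant map to the residue field of $L$. Hence unramified extensions of $\mathcal H(\eta)$ split on $B$. For a torsor $T$ as in the lemma, the monodromy group on $B$ is therefore a $p$-group of Frattini length at most $n$.

A $\Z/p$-torsor on $B$ has the form $y^p=1+f$ with $|f|<1$ and $f(0)=0$. It splits when the radius is multiplied by $|p|^2$. By induction, $T$ splits on the polydisc of radius $\delta'=|p|^{2n}\delta$. So for $a\in\O(T|_V)$, the Taylor series $\sum_\alpha\partial^\alpha(a)u^\alpha/\alpha!$ converges for $|u|\le\delta'$ at every Shilov point of $T|_V$, and hence for the spectral norm. These series define the required isomorphism on $N_V(\delta')$. By (T), the isomorphisms for different $V$ agree on some $\cR_{m'}$ independent of $T$.
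\end{proof}

\subsection{Controlled spaces}
Let $\bX$ be any small $v$-sheaf.

\begin{Definition}
A rigid space $S$ with a map to $\bX$ is \textbf{controlled} if there is $c$ with the following property: for every finite group $G$ and every $G$-torsor on $\bX$, the monodromy group over each component of $S$ lies in a subgroup of $G$ generated by $c$ elements.
\end{Definition}

Anything mapping to a controlled space is controlled. Conversely:

\begin{Lemma}\label{l:vK}
Let $S'\to S$ be either a surjection of quasi-compact separated rigid spaces, or a $\Z_p^d$-torsor of the associated diamonds. If $S'$ is controlled, so is $S$.
\end{Lemma}
\begin{proof}
In the first case, descent shows that a monodromy group over $S$ is generated by one conjugate of the monodromy group for each component of $S'$, and one element for each component of $S'\times_SS'$; see \cite[IX.5]{SGA1}. In the second case, it is an extension of a subquotient of $\Z_p^d$ by a monodromy group over $S'$.
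\end{proof}

\section{Branched covers of the Fargues--Fontaine curve}\label{s:FF}
Let $E|\Q_p$ be finite, with uniformiser $\pi$ and residue field $\mathbb F_q$. Let $F_0$ be a completed algebraic closure of $\mathbb F_q((\tau))$. In this section, $F$ denotes a complete algebraically closed extension of $F_0$, and $W(\O_F)$ its $\O_E$-Witt vectors. Let $\cX=\cX_{E,F}=Y/\varphi$ be the adic Fargues--Fontaine curve. We use the following facts; see \cite{FF}, \cite[\S II.1--2]{FS} and \cite{Wei}.
\begin{enumerate}
\item[(F1)] For a connected affinoid $U\subseteq Y$, the ring $\O(U)$ is a principal ideal domain. Its maximal ideals are the classical points $V(\pi-[a])$ in $U$, and their residue fields are complete and algebraically closed.
\item[(F2)] The map $a\mapsto t_a:=\sum_{i\in\Z}[a^{q^{-i}}]\pi^i$ is a bijection $\mathfrak m_F\to H^0(\cX,\O(1))$. A non-zero section has a single, simple zero, which determines it up to $E^\times$. Every classical point occurs in this way.
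\item[(F3)] We have $\cX\otimes_EE'=\cX_{E',F}$ for finite $E'|E$, and $\pi_1(\cX)=\mathrm{Gal}(\overline E|E)$. This group is generated by $[E:\Q_p]+2$ elements \cite[Theorem 7.4.1]{NSW}.
\end{enumerate}
For a finite set $B$ of classical points, a \textbf{cover of $(\cX,B)$} is a finite flat normal cover that is \'etale outside $B$. We use the same term for open subspaces. These covers form a Galois category, with group $\pi_1(\cX,B)$. Torsors on $(\cX,B)$ are understood in this category. The goal of this section is:

\begin{Theorem}\label{t:FF}
If $|B|=s\ge1$, then for every finite group $G$,
\[|\Hom(\pi_1(\cX,B),G)|\le|G|^{[E:\Q_p]+s+1}.\]
Hence $\pi_1(\cX,B)$ is finitely generated, by Proposition~\ref{p:group}.
\end{Theorem}

We show that the left hand side is independent of $B$, and then compute it by letting the points of $B$ collide.

\subsection{Annuli and discs}
Norms on $\Q_p$-algebras are spectral norms, with $|p|=1/p$. We use two kinds of affinoids in $Y$.

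An \emph{annulus} is a subspace $\{|[\beta]|\le|\pi|\le|[\alpha]|\}$ with $0<|\beta|<|\alpha|<1$. It has two Shilov points, given by Gauss norms. Its power-bounded functions are the convergent series over $W(\O_F)$ in $\pi/[\alpha]$ and $[\beta]/\pi$.

A \emph{disc} around $x=V(\pi-[a])$ is a subspace $\{|u|\le1\}$, where $u=(\pi-[a])/[\varpi]$ and $0<|\varpi|<|a|$. Its norm is multiplicative, and we call $|[\varpi]|$ its radius. Its ring $\O^\circ$ is the completion of $W(\O_F)[u]$. So if $C$ is the residue field of $x$, then
\begin{equation}\label{eq:disc}
\O^\circ/[\varpi]=(\O_C/\varpi^\sharp)[u].
\end{equation}

A cover of a disc, or of a concentric annulus in it, is \emph{Kummer} if it is a disjoint union of covers $y^m=u$. Every cover is Kummer near $x$, because the local ring at $x$ is a strictly henselian discrete valuation ring of residue characteristic $0$. If the radius is small in terms of $m$, then \eqref{eq:disc} shows that $\mu_m$ is constant on the disc and that $y^m=u$ is connected over every concentric circle. Morphisms between such Kummer covers then extend uniquely from any circle.

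The following uniform bound will replace a properness argument.

\begin{Lemma}\label{l:frame}
Let $F=F_0$. Let $U$ be an annulus or a disc, let $R=\O(U)$, and let $\xi\in R$ have simple zeros. Let $S$ be the normalisation of $R$ in a $G$-torsor over $R[1/\xi]$. Then there are $e_i,e_i'\in S$ for $1\le i\le2|G|+2$ with
\[\textstyle\sum_ie_i\,g(e_i')=\xi\,\delta_{g,1}\quad(g\in G),\qquad|e_i|\le c,\qquad|e_i'|\le c|\xi|.\]
Here $c$ depends only on $|G|$ for discs, and only on $|G|$ and $U$ for annuli.
\end{Lemma}
\begin{proof}
Write $S\cong R^r$ with $r=|G|$. We first construct $e_i\in S$ and $\ell_i\in\Hom_R(S,R)$, bounded at the Shilov points, with $\sum_i\ell_i(\cdot)e_i=\mathrm{id}$.

Let $k=\overline{\mathbb F}_q$. Let $\sigma\in F_0$ be a $p$-power root of a uniformiser of a finite extension of $k((\tau))$, and map $\Lambda=W(k)[[\sigma]]$ to $W(\O_F)$ by $\sigma\mapsto[\sigma]$. For suitable $\sigma$, any finite subset of $W(\O_F)$ can be approximated in $\Lambda$ as well as we like. In the case of an annulus, we may assume $|\alpha|=|\sigma|^a$ and $|\beta|=|\sigma|^b$, and put
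\[Q=\Lambda\langle x,y\rangle/(\sigma^ax-\pi),\qquad R_0=Q/(xy-\sigma^{b-a}).\]
In the case of a disc, we approximate $[a]$ by $h\in\sigma\Lambda$, assume $|\varpi|=|\sigma|^b$, and put $R_0=\Lambda\langle x\rangle/(\pi-h-\sigma^bx)$. Then $R_0/\sigma$ is $k[x,y]/(xy)$, respectively $k[x]$. Under $R_0\to R$, the Shilov points induce the discrete valuations at the generic points of $R_0/\sigma$.

At a Shilov point $\eta$, the spectral norm on $S\otimes\mathcal H(\eta)=\mathcal H(\eta)^r$ is within a factor $2$ of a norm $\|\cdot\|_\eta$ that has an orthonormal basis. For suitable $\sigma$ we can choose these bases in $\mathrm{Frac}(R_0)^r$. Let
\[M=\{v\in R_0[1/\sigma]^r:\ \|v\|_\eta\le1\text{ for all }\eta\}.\]
This is a finite $R_0$-module, and $M/\sigma$ embeds into its generic stalks. So $M$ is maximal Cohen--Macaulay. It is therefore locally free, except possibly at the node in the case of an annulus.

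At the node, $M$ is generated by $\dim_kM/(\sigma,x+y)=2r$ elements. As $Q$ is regular, $M$ is locally the cokernel of a square matrix $\phi$ over $Q$, and there is $\psi$ with $\phi\psi=\psi\phi=xy-\sigma^{b-a}$ \cite{Eis}. Differentiating in $y$ gives $\phi'\psi+\phi\psi'=x$. So multiplication by $x$ on $M$ factors locally through a free $R_0$-module, and $x$ kills $\mathrm{Ext}^1_{R_0}(M,-)$.

By Forster's bound \cite{For} there is a surjection $R_0^{2r+2}\to M$. It splits in the case of a disc, and splits up to the factor $x\in R^\times$ in the case of an annulus. This gives the $e_i$ and $\ell_i$.

Since the ramification is tame, $\ell_i=\mathrm{tr}(\xi^{-1}e_i'\,\cdot)$ for some $e_i'\in S$. The asserted identity follows from the linear independence of the elements of $G$. Finally, if $L$ is a factor of $S\otimes\mathcal H(\eta)$ and $v\in L^\times$, then $\mathrm{tr}(v\cdot v^{-1})=[L:\mathcal H(\eta)]$ divides $r$. Thus $|\xi^{-1}e'_i|_\eta\le|r|^{-1}|\ell_i|_\eta$.
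\end{proof}

\subsection{Limits of covers}
Let $\omega$ be an ultrafilter on a set of indices $j$; ``almost all'' refers to $\omega$. For valued fields $F_j$, let $F^\omega$ be the completed field of bounded sequences modulo null sequences. Every complete extension of an algebraically closed, non-trivially valued field embeds into such an ultrapower of it, because classical points are dense in Berkovich affine spaces.

For uniform Banach $\Q_p$-algebras $R_j$, put $R^\natural=(\prod_\omega R_j^\circ)[1/p]$, and let $R^\omega$ be its separated $p$-adic completion.

\begin{Lemma}\label{l:ultra}
Base change $\FEt(R^\natural)\to\FEt(R^\omega)$ is an equivalence, and base change $\FEt(R^\natural)\to\FEt(\prod_\omega R_j)$ is fully faithful.
\end{Lemma}
\begin{proof}
The first claim holds because $\prod_\omega R_j^\circ$ is henselian along $p$ \cite[\S5.4]{GR}. For the second, $R^\natural$ is integrally closed in $\prod_\omega R_j$. This persists after \'etale base change, so no new idempotents appear.
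\end{proof}

Objects of $\FEt(\prod_\omega R_j)$ are sequences of finite \'etale $R_j$-algebras of bounded degree, defined for almost all $j$. We apply this in two situations.
\begin{enumerate}
\item[(I)] We are given fields $F_j$ and elements $a_{j,1},\dots,a_{j,s}\in\mathfrak m_{F_j}$, whose limits are non-zero elements of $\mathfrak m_{F^\omega}$ defining distinct points of $\cX_{F^\omega}$. Put $\xi_j=\prod_it_{a_{j,i}}$. Let $U_j\subseteq Y_{F_j}$ and $U\subseteq Y_{F^\omega}$ be the annuli defined by fixed $\alpha,\beta\in F_0$. The limit space is $\cX_{F^\omega}$.
\item[(II)] We are given discs $\{|u_j|\le1\}$ over $F_0$ whose radii tend to $0$. Let $C$ be the ultraproduct of the residue fields of their centres. For $\rho\in p^\Z$, let $U_j=\{|u_j|\le\rho\}$ and $U=\B^1_C(\rho)$. The limit space is the analytic affine line over $C$. We are also given functions $\xi_j$ whose limit is a separable polynomial.
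\end{enumerate}
In both cases $B_j$ and $B$ denote the zeros of $\xi_j$ and of its limit $\xi$. If $U'$ is a second choice that contains $U$ in its interior, then
\begin{equation}\label{eq:sandwich}
\O(U)\subseteq\O(U_j)^\omega,\quad\text{and restriction maps }\O(U'_j)^\omega\text{ into }\O(U).
\end{equation}
In (I), the inclusion follows from the formula for Gauss norms. The second statement holds because the series describing $\O^\circ(U_j')$ converge on $U_j$ at a rate independent of $j$. In (II), both statements follow in the same way from \eqref{eq:disc}.

\begin{Proposition}\label{p:limit}
In either situation, each cover of the limit space branched in $B$ functorially ``spreads out'' to covers of $(U_j,B_j)$ for almost all $j$, with the same local monodromy. Moreover:
\begin{enumerate}
\item A sequence of morphisms between spread-out covers over $U_j'$ is induced over $U_j$ by a unique morphism over $U$. In \textup{(I)}, spreading out is thus a fully faithful functor to sequences of covers of $(\cX_{F_j},B_j)$.
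\item Assume that all fields $F_j$ are $F_0$. Let $T_j$ be covers of bounded degree, branched in $B_j$, of $\cX$ in case \textup{(I)}, or of discs $\{|u_j|\le\rho_j\}$ with $\rho_j\to\infty$ in case \textup{(II)}. Then the $T_j$ are spread out from a cover of the limit space.
\end{enumerate}
\end{Proposition}
\begin{proof}
By Abhyankar's lemma, a cover of $(U,B)$ of degree at most $n$ is the same as an equivariant finite \'etale cover of $\O(U)[\zeta_m,y]/(y^m-\xi)$ of that degree, where $m=n!$. The formation of this ring commutes with $(-)^\omega$, since $|\xi_j|$ is bounded above and below at the Shilov points. Lemma~\ref{l:ultra} and \eqref{eq:sandwich} now give the functor and part (1). All constructions commute with restriction and with $\varphi$, so in (I) they descend to $\cX$.

For part (2), we may assume that the $T_j$ are $G$-torsors.

\emph{Step 1: The limit.} Let $S_j$ be the ring of $T_j$ over $U_j'$. By Lemma~\ref{l:frame} and the criterion \cite[Theorem 1.3]{CHR}, the ring $S^\natural[1/\xi]$ is a $G$-torsor over $\O(U'_j)^\natural[1/\xi]$. By base change along \eqref{eq:sandwich}, for growing $U$, we obtain a cover $T$ of the limit space. Let $T_j'$ be its spreading out. Fix $\epsilon>0$. Over $U_j\cap\{|\xi_j|\ge\epsilon\}$, the sequences $T_j$ and $T_j'$ come from the same \'etale algebra over the ultraproduct. So by Lemma~\ref{l:ultra} they are canonically isomorphic there.

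\emph{Step 2: Covers are uniformly Kummer.} We claim that covers of bounded degree of discs of radii $r_j$, branched only at the centres, are Kummer on the discs of radii $\epsilon r_j$, for some $\epsilon>0$ and almost all $j$. Let $r_j'$ be the largest radius of the form $p^{-n}r_j$ on which the $j$-th cover is Kummer. If $r_j'/r_j\to0$, then the discs of radii $r_j'$ put us in situation (II) with $B=\{0\}$. Step 1 gives a finite \'etale cover of $\mathbb G_{m,C}^{\mathrm{an}}$. By L\"utkebohmert's Riemann existence theorem \cite{Lut}, finite \'etale covers of the analytification of a variety over $C$ are algebraic, so this cover is Kummer. By Step 1, almost all of our covers are then Kummer on the annulus between the radii $r_j'$ and $pr_j'$. Hence they are Kummer on the disc of radius $pr_j'$, a contradiction.

\emph{Step 3: Conclusion.} The points of $B_j$ stay apart. So by Step 2, both $T_j$ and $T_j'$ are Kummer on small disjoint discs covering $\{|\xi_j|\le\epsilon\}$, for some $\epsilon$. The isomorphism from Step 1 extends over these discs.
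\end{proof}

\subsection{Moving and colliding the branch points}
Fix a finite group $G$. Let $t_1,\dots,t_s$ be non-zero sections of $\O(1)$ with distinct zeros. Let $Z$ be either $\cX$ or its cover $y^s=t_1\cdots t_s$, punctured at the $s$ points over these zeros. Define
\[\nu(F;t_1,\dots,t_s)=\textstyle\sum_T|\mathrm{Aut}(T)|^{-1}\in\frac1{|G|}\mathbb N\cup\{\infty\},\]
where $T$ runs through the isomorphism classes of $G$-torsors on $Z$. If $E$ contains a primitive $|G|$-th root of unity, we fix one. The local monodromy at each puncture is then a conjugacy class in $G$, and we also allow the variant of $\nu$ in which these classes are prescribed.

\begin{Proposition}\label{p:constant}
The number $\nu$ is finite and independent of $F$ and of the $t_i$.
\end{Proposition}
\begin{proof}
Given $F'|F$, embed $F'$ into an ultrapower $F^\omega$. A cover defined over $F$ spreads out to the constant sequence. So by Proposition~\ref{p:limit}(1), base change to $F'$ is fully faithful, and
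\[\nu(F)\le\nu(F')\le\nu(F^\omega)\le\nu(F).\]
Thus $\nu$ is invariant under field extension. By Proposition~\ref{p:limit}, it also commutes with ultralimits of configurations over $F_0$. As any $F$ embeds into some $F_0^\omega$, it remains to treat $F=F_0$.

Fix all sections but one, and write that one as $t_a$. The admissible $a$ form the Berkovich punctured open disc over $F_0$ with some classical points removed, by (F2). This space is connected and its classical points are dense. By the above, $\nu$ is a function on it whose value at any point is the limit of its values along any ultrafilter of classical points converging to that point. So $\nu$ is continuous, and hence constant. Any two configurations are joined by finitely many such moves.

For finiteness, suppose that $T_1,T_2,\dots$ are pairwise non-isomorphic covers of $(\cX,B)$ of bounded degree. Let $T$ be their limit over $F'=F_0^\omega$, for a non-principal $\omega$. The Berkovich spectrum of $F'\hat\otimes_{F_0}F'$ is connected, because the tensor norm is multiplicative \cite[Corollaire 3.14]{Poi}. Consider the set of its points at which the two pullbacks of $T$ are geometrically isomorphic. By Proposition~\ref{p:limit}(1), this set and its complement are closed under ultralimits. It contains the diagonal point, so it is everything. Apply this to the two natural embeddings $F'\to(F')^\omega$. We find $T\cong T_{j,F'}$ for almost all $j$, which contradicts the full faithfulness of base change.
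\end{proof}

From now on let $F=F_0$. Choose linearly independent sections $t,t'$, and let $x$ be the zero of $t$. For distinct $b_1,\dots,b_s\in E$ and $j\in\mathbb N$, put $t_{j,i}=t-\pi^jb_it'$. Let $B_j$ be the set of their zeros. Up to units with constant limit, the functions $u_j=t/(\pi^jt')$ are coordinates as in (II), with $B=\{b_1,\dots,b_s\}$.

\begin{Lemma}\label{l:cusp}
Fix $n$. For almost all $j$, the covers of $(\cX,B_j)$ of degree at most $n$ are equivalent to the triples consisting of a cover of $(\cX,x)$ and a finite \'etale cover of $\mathbb A^1_C\smallsetminus B$, both of degree at most $n$, and an isomorphism between the Kummer covers that they induce at $x$ and at $\infty$.

For $c\in E^\times$ and $s\le n$, the cover $y^s=c\prod_it_{j,i}$ corresponds to $\cX\otimes_EE[y]/(y^s-c)$ and $y^s=\prod_i(u-b_i)$.
\end{Lemma}
\begin{proof}
There are finitely many covers of $\mathbb A^1_C\smallsetminus B$ of degree at most $n$, and all are algebraic \cite{Lut}. Choose $\rho$ such that all are Kummer on $|u|\ge\rho/p$. For almost all $j$, every cover of $(\cX,B_j)$ of degree at most $n$ restricts on $|u_j|\le\rho$ to the spreading out of one of them; otherwise a sequence of counterexamples would contradict Proposition~\ref{p:limit}(2). Such a cover is therefore Kummer on $\rho/p\le|u_j|\le\rho$. Replacing its inner part by a Kummer cover gives a cover of $(\cX,x)$.

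Conversely, by Proposition~\ref{p:constant} there are finitely many covers of $(\cX,x)$ of degree at most $n$. For large $j$ they are all Kummer on $|u_j|\le\rho$, so we can reverse the construction. Morphisms correspond by Proposition~\ref{p:limit}(1). The last claim holds since $\prod_i(1-b_i/u_j)$ is an $s$-th power on $|u_j|\ge\rho/p$ when $\rho$ is large.
\end{proof}

\subsection{Counting covers}\label{s:count}
\begin{proof}[Proof of Theorem~\ref{t:FF}]
Put $a_E=|\Hom(\pi_1(\cX,x),G)|$. The group $\pi_1(\mathbb A^1_C\smallsetminus B)$ is free on the loop at infinity and $s-1$ further generators. So Proposition~\ref{p:constant} and Lemma~\ref{l:cusp} give
\begin{equation}\label{eq:s}
|\Hom(\pi_1(\cX,B),G)|=a_E|G|^{s-1}.
\end{equation}
We must show that $\theta_E:=a_E/|G|^2$ is at most $|G|^{[E:\Q_p]}$.

Suppose that $\mu_n\subseteq E$. For $c\in E^\times$, let $Z_c$ be the punctured curve $y^n=c\,t_1\cdots t_n$, and put $E_c=E[y]/(y^n-c)$. As $c$ can be absorbed into $t_1$, the counts of $G$-torsors on $Z_c$ do not depend on $c$. By Lemma~\ref{l:cusp}, we may compute them by gluing $\cX\otimes E_c$, punctured at the $n$ points over $x$, to a connected algebraic curve $\Gamma$ over $C$. This curve has some genus $g$, it has $n$ punctures along which we glue, and it has $n$ further punctures. We compare $c=1$, where $E_c=E^n$, with a value of $c$ for which $E_c$ is a field.

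\emph{Step 1: Arbitrary ramification.} Topologically, $\Gamma$ retracts onto its $n$ gluing circles together with $2g+2n-2$ arcs. Each arc multiplies $\nu$ by $|G|$. So $\cX\otimes E_1$ and $\cX\otimes E_c$, punctured over $x$, have the same $\nu$. By \eqref{eq:s} this says $(a_E/|G|)^n=a_{E_c}|G|^{n-2}$, that is,
\begin{equation}\label{eq:mult}
\theta_{E_c}=\theta_E^{\,n}.
\end{equation}

\emph{Step 2: Prescribed ramification.} Assume that $E$ contains the roots of unity of order $|G|!$. Let $n\le|G|$ and $c=\pi$. For a connected punctured curve $Z$, define the central element
\[D(Z)=\textstyle\sum_\varrho\varrho(\gamma)\in\mathbb C[G].\]
Here $\gamma$ is the loop around the first puncture, and $\varrho\colon\pi_1(Z)\to G$ runs through the homomorphisms unramified at all other punctures. Let $D$ and $D'$ be these elements for the once-punctured curves $\cX_E$ and $\cX_{E_c}$. Let $H=\sum_{g_1,g_2\in G}[g_1,g_2]$. Gluing a handle multiplies $D(Z)$ by $H$. Hence
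\[D(Z_1)=D^nH^g,\qquad D(Z_c)=D'H^{g+n-1}.\]
For the second formula, note that $D(Z_c)$ depends only on the counts with prescribed monodromy for the $n$-punctured curve $\cX_{E_c}$. By Proposition~\ref{p:constant} and Lemma~\ref{l:cusp}, we may replace this curve by the once-punctured one glued to a sphere with $n+1$ holes. That sphere and $\Gamma$ together have genus $g+n-1$.

On the irreducible representation with character $\chi$, the element $H$ acts by the non-zero scalar $(|G|/\chi(1))^2$. Therefore $D'/H=(D/H)^n$. Let $\theta_\chi$ be the scalar by which $D/H$ acts; for the trivial character it is $\theta_E$. The coefficient of $1$ in $D'$ counts unramified homomorphisms, so
\[|\Hom(\pi_1(\cX_{E_c}),G)|=\textstyle\frac1{|G|}\sum_\chi\chi(1)^2\big(\frac{|G|}{\chi(1)}\big)^2\theta_\chi^{\,n}=|G|\sum_\chi\theta_\chi^{\,n}.\]
Put $A=|G|^{[E:\Q_p]+1}$. By (F3), we get $|\sum_\chi\theta_\chi^{\,n}|\le A^n$ for all $n\le|G|$. By Newton's identities, the $n$-th elementary symmetric function of the $\theta_\chi$ then has absolute value at most $A^n$. Hence $|\theta_\chi|\le2A$ for all $\chi$, and in particular $\theta_E\le2|G|^{[E:\Q_p]+1}$.

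\emph{Step 3: General $E$.} There are towers of Kummer extensions of prime degree, of arbitrarily large total degree, from $E$ to fields $E'$ to which Step 2 applies. Indeed, adjoin $\mu_\ell$ for the primes $\ell\le|G|$ in increasing order, then the remaining roots of unity, and then square roots of uniformisers. By \eqref{eq:mult},
\[\theta_E^{[E':E]}=\theta_{E'}\le2|G|^{[E':\Q_p]+1}.\]
Letting $[E':E]\to\infty$ finishes the proof.
\end{proof}

\section{Frobenius curves}
From now on $F=K^\flat$, and curves, discs and annuli are ordinary analytic ones over $F$. Let $\bX$ be a small $v$-sheaf over $\Spd F=\Spd K$ with open diagonal, such as $X/\cR$. We denote all maps to $\bX$ by $f$. If $S$ is an affinoid over $F$ mapping to $\bX$, then $S\times_{\bX}S$ contains a tube around the diagonal. This means:
\begin{itemize}
\item[(O)] Two maps to $S$ that are sufficiently close, in a sense depending only on $S\to\bX$, induce the same map to $\bX$. In particular, $f$ is constant near every classical point.
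\end{itemize}

To \emph{shrink} an annulus means to replace it by a concentric sub-annulus of positive width, open or closed as needed. After shrinking, a non-zero function becomes a unit. Likewise, a finite \'etale cover becomes monogenic, and by semistable reduction it becomes a disjoint union of annuli.

\subsection{Definition, and prolongation of ends}
\begin{Definition}
A \textbf{Frobenius curve} consists of the following.
\begin{enumerate}
\item A smooth separated curve $W$ without boundary and without proper components, which is the union of a compact set and finitely many disjoint open annuli. These are its \emph{ends}, and each leaves all compact subsets of $W$ in exactly one direction, called outward.
\item A partition of the ends into pairs $(A,A')$, with bijections $\phi\colon A\to A'$ that are given in suitable coordinates by $u\mapsto u^{p^n}$ for some $n\ge0$, and that take the outward direction to the inward direction.
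\end{enumerate}
A map to $\bX$ is a map $f\colon W\to\bX$ with $f\phi=f$ for all $\phi$.
\end{Definition}

Each $\phi$ is an isomorphism of diamonds, and gluing along them gives a diamond $\cW$ with compact Hausdorff Berkovich space. It does not change if we shrink a pair of ends and discard the parts of $W$ beyond them.

We will twice use the following interpolation. Let $A$ be an annulus, oriented by increasing $|u|$. Let $A^-$ and $A^+$ be disjoint closed sub-annuli, with $A^-$ first. Choose $b\in F$ with $|b|$ strictly between them. For $M$ prime to $p$, put
\begin{equation}\label{eq:interp}
[g^-,g^+]=\frac{g^-+hg^+}{1+h},\qquad h=(u/b)^M.
\end{equation}
As $M\to\infty$, this tends to $g^\pm$ uniformly on $A^\pm$.

Now let $A$ map to $\bX$, and let $A_1,A_2$ be finite \'etale covers of $A$. Suppose that $A_1$ occurs as a union of unpaired ends of a curve mapping to $\bX$, with outward direction given by the orientation of $A$. We say that $A_1$ can be \emph{prolonged} to $A_2$ if, by shrinking and attaching further pieces along maps $\phi$ as above, compatibly with $f$, we can replace these unpaired ends by the restriction of $A_2$ to a sub-annulus.

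\begin{Lemma}\label{l:prolong}
If the degrees of $A_1$ and $A_2$ are positive and congruent modulo $p-1$, then $A_1$ can be prolonged to $A_2$.
\end{Lemma}
\begin{proof}
Suppose first that the degrees are equal. After shrinking, the covers are given by monic polynomials $Q^-,Q^+$ over $\O(A)$ with invertible discriminants. Normalise $A$ in the algebra defined by the monic polynomial $[Q^-,Q^+]$. This gives a smooth curve finite over $A$. For large $M$, Hensel's lemma identifies it with $A_1$ over $A^-$ and with $A_2$ over $A^+$. We attach its part between $A^-$ and $A^+$.

It remains to change the degree by $p-1$. For small $\eta\neq 0$, the equation $w^p+\eta w=u$ defines an annulus $\tilde A$ with coordinate $w$ that is finite \'etale of degree $p$ over $A$. By (O), the covering map and the map $\phi\colon w\mapsto w^p$ induce the same map $\tilde A\to\bX$. Gluing along $\phi$ therefore prolongs $\tilde A$ to $A$, and also $A$ to $\tilde A$. Combining this with the first case proves the lemma.
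\end{proof}

\subsection{Descent to the Fargues--Fontaine curve}
\begin{Theorem}\label{t:Frob}
Given a Frobenius curve mapping to $\bX$, every affinoid subdomain $S\subseteq W$ disjoint from the ends is controlled.
\end{Theorem}
\begin{proof}
\emph{Step 1: A meromorphic function $z$ with $\phi^*z=z^{p^n}$.} After shrinking the ends, $W$ is relatively compact in an affinoid curve mapping to $\bX$, since a quasi-compact separated curve without proper components is affinoid \cite{FM}. Choose a function $z_0$ on it with $dz_0\ne0$ on every component. After adding a constant, it has simple zeros. For a gluing $\phi\colon A\to A'$ of degree $p^n$, put
\[z_1=(\phi^*z_0)^{1/p^n}\in\O(A),\]
which also has non-zero differential. By (O) there is $\epsilon\le1$ such that $f$ is constant on all discs $|u/u_0-1|<\epsilon$ in these annuli. Scale $z_0$ so that $|z_0|\le\epsilon/4$ and all $|z_1|\le\epsilon/4$.

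If $z_0=z_1$ on $A$, this gluing needs no change. Otherwise shrink $A$ so that $z_0$ and $z_1$ are \'etale and $z_0$, $z_1$, $z_0-z_1$ are units. Let $z'$ be the sum of $[z_0,z_1]$ and a very small constant, chosen so that its zeros are simple. For large $M$, Hensel's lemma gives automorphisms $\alpha^\pm$ of $A^\pm$ close to the identity with
\[z'=z_0\circ\alpha^-\text{ on }A^-,\qquad z'=z_1\circ\alpha^+\text{ on }A^+.\]
By (O) we have $f\alpha^\pm=f$. Insert the annulus from $A^-$ to $A^+$ as a new piece, glued by $\alpha^-$ and $\phi\alpha^+$. Then $z_0$ and the functions $z'$ define the required $z$.

Let us describe its poles. We have $[z_0,z_1]=z_1+(z_0-z_1)/(1+h)$. The inequality $|1+h|<1$ holds only in the residue discs of the zeros $u_0$ of $1+h$, and there $|1+h|=|u/u_0-1|$. So $\{|z|>1/2\}$ is a finite disjoint union of open discs, on each of which $1/z$ is a coordinate and $f$ is constant.

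\emph{Step 2: Removing zeros and poles.} The number of zeros minus the number of poles of $z$ is the sum of the outward slopes of $\log|z|$ on the ends. These slopes cancel in pairs. So we can match each pole with a zero.

Choose $1/2<r_1<r_2<1$ and a large $m$. Near each pole remove $\{|z|\ge r_2\}$, and near each zero remove $\{|z|\le r_1^{p^m}\}$. For each matched pair, glue the new ends by
\[\{r_1<|z|<r_2\}\to\{r_1^{p^m}<|z|<r_2^{p^m}\},\qquad z\mapsto z^{p^m}.\]
The new ends map to finitely many $F$-points of $\bX$, and these points are open subsheaves. We replace $\bX$ by the quotient that identifies them. It still has open diagonal, and every torsor descends to it after a choice of trivialisations at these points. We now have a Frobenius curve mapping to $\bX$ on which $|z|$ is bounded away from $0$ and $1$.

\emph{Step 3: A branched cover of $\D^*/\varphi$.} Let $\D^*$ be the punctured open unit disc over $F$, with $\varphi(z)=z^p$. The function $z$ defines a map $\cW\to\D^*/\varphi$. Its pullback to $\D^*$ is the diamond of an ordinary curve, glued from the Frobenius twists $(W,\O_W^{p^k})$ for $k\in\Z$, with the functions $z^{p^k}$. The map from this curve to $\D^*$ is separated, without boundary and topologically proper, and it has finite fibres. So it is finite. Hence $\cW\to\D^*/\varphi$ is finite \'etale away from finitely many classical points $b$.

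Around each $b$ choose closed discs $D_b''\subsetneq D_b$ and a still smaller open disc $D_b'$. Take them so small that the preimage of $D_b$ is a union of small discs on which $f$ is constant. Let $\Omega$ be the complement of the $D'_b$. It is quasi-compact, and $\cW_\Omega\to\Omega$ is finite \'etale.

\emph{Step 4: Descent.} We have $\D^*=\Spd F\times\Spd\Q_p^{\mathrm{cyc}}$, where $\Gamma_m=1+p^m\Z_p$ acts by $z\mapsto(1+z)^\gamma-1$. The \'etale site of $\D^*/(\varphi\times\Gamma_m)$ is that of $\cX_{E,F}$ for $E=\Q_p(\mu_{p^m})$; see \cite{Wei} and \cite[\S II.1]{FS}.

For large $m$, the group $\Gamma_m$ preserves our discs, and $\Omega=\varprojlim_m\Omega/\Gamma_m$. By \cite[Proposition 11.23]{Sch17}, the cover $\cW_\Omega$ descends to a finite \'etale cover $Z^\circ\to\Omega/\Gamma_m$ for some $m$. The locus in $\cW_\Omega\times\underline{\Gamma_m}$ where $f(\gamma w)=f(w)$ is open and contains $\cW_\Omega\times\{1\}$. By quasi-compactness it is everything after increasing $m$. So $f$ descends to a map $Z^\circ\to\bX$, which is locally constant over $(D_b\smallsetminus D_b')/\Gamma_m$.

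We now regard $Z^\circ$ as a cover of an open subspace of $\cX_{E,F}$, and fill in the holes. Let $\eta$ be the image of the Gauss point of $D_b''$. The fibre of $Z^\circ$ at $\eta$ is defined by a separable polynomial. Approximate its coefficients by meromorphic functions on an annulus of $Y$ that contains the image of $D_b$. By Krasner's lemma, the resulting finite normal cover is isomorphic to $Z^\circ$ on a neighbourhood of $\eta$. Use it over the image of $D_b''$, and use $Z^\circ$ outside. This gives a cover $Z$ of $(\cX_{E,F},B)$ for some finite set $B$.

\emph{Step 5: Conclusion.} Let $T$ be a torsor on $\bX$. Its pullback to $Z^\circ$ is trivial near the points above $\eta$, so it extends to $Z$, trivially over the filled holes. By Theorem~\ref{t:FF}, the components of the punctured curve $Z$ have finitely generated fundamental groups. Note that $Z$ does not depend on $T$.

Finally, the complement in $S$ of finitely many small open discs maps to $Z$, compatibly with $T$. As $T$ is trivial on slightly larger discs, removing them changes neither the components of $S$ nor the monodromy groups. So $S$ is controlled.
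\end{proof}

\section{Frobenius curves in a proper rigid space}\label{s:construction}
Let $X$ be connected, smooth and proper of dimension $d\ge1$. Let $\bX=X/\cR$ for an open equivalence relation $\cR$.

\subsection{Tilted charts}
\begin{Lemma}\label{l:charts}
There are an affinoid $\cV$ over $F$, a map of diamonds $\cV\to X$, a finite \'etale map $z=(z_1,\dots,z_d)\colon\cV\to\B^d$, and $\rho<1$ with the following property. The subspace $z^{-1}(\B^d(\rho))$ contains affinoids $\cU_i$ that are $\Z_p^d$-torsors over finitely many affinoids $U_i\subseteq X$, and the Berkovich interiors of the $U_i$ cover $X$.
\end{Lemma}
\begin{proof}
By \cite[Lemma 5.3]{Sch13}, there are finitely many affinoids $V_i\subseteq X$ with maps to the torus $\mathbb T^d$ that are composites of rational embeddings and finite \'etale maps, and rational subsets $U_i\subseteq V_i$ whose closures lie in $V_i$ and whose interiors cover $X$. Pull these back to the perfectoid torus and tilt. The results are the perfections of affinoids $\cU_i\subseteq\cV_i$ \'etale over $\mathbb T^d_F$. Let $\cV=\coprod\cV_i$ and $\cU=\coprod\cU_i$, and let $x_1,\dots,x_d$ be the \'etale coordinates.

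Let $y\in\O^\circ(\cV)$, let $\Spa(L,\O_L)\to\cU_i$ be a geometric point, and let $L^+\subseteq\O_L$ be any open valuation ring containing $\O_F$. As $X$ is proper, the induced point of $X$ extends to $\Spa(L,L^+)$. The extension lands in the closure of $U_i$, hence in $V_i$, and so it lifts to $\cV_i$. Thus $y\in L^+$ for all such $L^+$, so the residue of $y$ lies in the residue field of $F$. Applying this at the Shilov points of $\cU$, we find a non-constant monic polynomial $Q$ over $\O_F$ with $|Q(y)|<1$ on $\cU$.

Composing a Noether normalisation with such polynomials gives a finite map $(y_1,\dots,y_d)\colon\cV\to\B^d$ with $|y_k|<1$ on $\cU$. Put $z_k=y_k^p+\varpi x_k$ for some $0<|\varpi|<1$. Then $z$ is \'etale. It is finite because its reduction is finite \cite[6.3.5]{BGR}.
\end{proof}

Since $z$ is finite \'etale, a small perturbation of the composite of a map to $\cV$ with $z$ lifts uniquely to a small perturbation of that map.

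\subsection{A Lefschetz theorem}
Choose $\rho<\rho'<r<1$ in $|F^\times|$, an integer $n$ prime to $p$, and $\kappa\in F$ with $|\kappa|=\rho'^{\,n}$. Let $u$ be the coordinate on $\B^1$, and put
\[g_k=(z_k^n-u^n)/\kappa,\qquad P=\{|g_1|,\dots,|g_d|\le1\}\subseteq\cV\times\B^1.\]
The space $P$ maps to $\bX$ through $\cV$, and it contains each $\cU_i\times\{0\}$. The map $(g,u)\colon P\to\B^d\times\B^1$ is finite flat. We view $P$ as a family of curves over $\B^d$. Its central fibre $P_0=\{g=0\}$ is the preimage of the lines $z_k=\zeta_ku$ with $\zeta_k^n=1$.

On $P_{\ge r}=P\cap\{|u|\ge r\}$ we have $z_k=\zeta_ku(1+\kappa g_k/u^n)^{1/n}$ for locally constant $\zeta_k$. Hence $|z_k-\zeta_ku|\le(\rho'/r)^n$. We fix $n$ so large that this perturbation lifts to $\cV$ and that (O) applies to it. We obtain a retraction
\begin{equation}\label{eq:retract}
q\colon P_{\ge r}\to P_{0,\ge r}\qquad\text{with}\qquad u\circ q=u,\quad f\circ q=f.
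\end{equation}

\begin{Lemma}\label{l:Lef}
If $P_{0,\le r}$ is controlled, then so is $P_{\le r}$.
\end{Lemma}
\begin{proof}
Let $T$ be a torsor on $\bX$. It suffices to show that $\pi_0(T|_{P_{0,\le r}})\to\pi_0(T|_{P_{\le r}})$ is bijective. It is surjective by finite flatness. For injectivity we extend idempotents by a Hartogs argument.

Let $R$ and $R'$ be the rings of the disc $|u|\le r$ and of the circle $|u|=r$. The ring $S=\O(T|_{P_{\le r}})$ is finite projective over $R\langle g\rangle$. An idempotent $e\in S/(g)$ lifts uniquely to an idempotent of $S\otimes R[[g]]$. By \eqref{eq:retract}, it also lifts to the idempotent $q^*e$ of $S\otimes R'\langle g\rangle$. By uniqueness, the two lifts agree in $S\otimes R'[[g]]$. As $R[[g]]\cap R'\langle g\rangle=R\langle g\rangle$, they lie in $S$.
\end{proof}

\subsection{Continuing the ends}
The next lemma shows that any annulus can be continued approximately to a curve in $P$. By \eqref{eq:retract}, the ends of this curve are again approximately those of $P_0$.

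\begin{Lemma}\label{l:continue}
Let $A$ be an annulus over $F$ with a map to $X$. After shrinking $A$, there are an annulus $A'$ finite \'etale over $A$, a smooth curve $W_A\to P$ that is finite over the $u$-disc and \'etale over $u\neq0$, and an open embedding $A'\hookrightarrow W_A\cap\{|u|\le\rho\}$, such that the two resulting maps $A'\to\bX$ agree.
\end{Lemma}
\begin{proof}
Shrink $A$ to a closed annulus that maps into one $U_i$. Then $\tilde A=A\times_X\cU_i$ is a limit of finite \'etale covers $A_m\to A$, and the union of the rings $\O(A_m)^{1/p^m}$ is dense in $\O(\tilde A)$. So $z\colon\tilde A\to\B^d(\rho)$ is approximated by a map $\ell$ defined on $A_m^{1/p^m}$. On $\tilde A$, this map lifts to a map to $\cV$ close to the given one. After increasing $m$, the lift is defined on $A_m^{1/p^m}$. By (O), the maps $A_m^{1/p^m}\to\bX$ through $A$ and through $\cV$ agree, as we can check on the $v$-cover $\tilde A$.

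After shrinking, a component $A'$ of $A_m^{1/p^m}$ is an annulus. Choose a coordinate $u$ on it with $|u|\le\rho$. By (O), we may perturb the finite map $A'\to A$ by a small multiple of $u$, and then shrink, to make it \'etale. Likewise we may assume that the coordinates $\ell_k$ of $\ell$ are Laurent polynomials in $u$.

Choose $\vartheta\in\O_F\smallsetminus\{0\}$ and $a\geq 0$ such that all $\vartheta u^a\ell_k$ lie in $\O_F[u]$. For a large multiple $M$ of $p$, consider the curve over the $u$-disc defined by
\[\vartheta u^a\big(z_k-\ell_k(u)\big)+g_k^M=0\qquad(k=1,\dots,d).\]
It is finite over the disc, and it is \'etale over $u\ne0$ because $p\mid M$. On it we have $|g_k|^M\le\max(1,|z_k|)$, which forces $|z_k|\le1$ and $|g_k|\le1$. Let $W_A$ be the normalisation of its preimage in $P$.

For $|z_k|,|u|\le\rho$ we have $|g_k|\le(\rho/\rho')^n<1$. So for large $M$, Hensel's lemma gives a solution of the equations over $A'$ that is arbitrarily close to $\ell$. It lifts to a section $A'\to W_A$, which is an open embedding. By (O) this section induces the required map to $\bX$.
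\end{proof}

\begin{Proposition}\label{p:close}
There is a Frobenius curve mapping to $\bX$ which contains the normalisation of $P_{0,\le r}$ as an affinoid subdomain disjoint from its ends.
\end{Proposition}
\begin{proof}
Choose an open interval $I\subseteq(r,1)$ such that $P_0\cap\{|u|\in I\}$ is a disjoint union of annuli $A$. Apply Lemma~\ref{l:continue} to each of them, shrinking $I$ as necessary. Let $W$ be the disjoint union of $p-1$ copies of the normalisation of $P_0$ and $p-1$ copies of each $W_A$, all restricted to $|u|<\sup I$. After shrinking $I$ again, the ends of $W$ are the components of $W\cap\{|u|\in I\}$. By \eqref{eq:retract}, each end is a finite \'etale cover of one of the annuli $A$, compatibly with $f$.

Fix $A$, oriented by increasing $|u|$. The ends above it form a cover whose degree is a positive multiple of $p-1$. By Lemma~\ref{l:prolong}, we can prolong them to $p-1$ copies of $A'$, suitably shrunk.

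Now cut one copy of $W_A$ along $A'$. This creates two ends, one directed along the orientation of $A'$ and one against it. So we have $p$ ends directed along $A'$. By Lemma~\ref{l:prolong} applied over $A'$, they can be prolonged to a single one. We glue this to the remaining end of the cut, discarding the stretch of $A'\subseteq W_A$ used up by the prolongation. Once we have done this for every $A$, all ends are paired.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem~\ref{t:main}]
We may assume $d\ge1$. Choose $\bX$ as in Lemma~\ref{l:descent}. By Proposition~\ref{p:close} and Theorem~\ref{t:Frob}, the normalisation of $P_{0,\le r}$ is controlled. By Lemmas~\ref{l:vK} and~\ref{l:Lef}, so are $P_{0,\le r}$ and $P_{\le r}$. Hence the $\cU_i$ are controlled. By Lemma~\ref{l:vK} again, so are the $U_i$ and finally $X$, say with constant $c$.

Each finite quotient of the Galois group of the compositum is dominated by the group $G$ of a connected torsor that descends to $\bX$. The monodromy group of this torsor is $G$ itself, so $G$ is generated by $c$ elements.
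\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:frattini}]
Let $G$ be a finite quotient of $\pi_1^{(n)}(X)$. The subgroup $\Phi(O_p(G))$ lies in the Frattini subgroup of $G$, so dividing by it does not change the number of generators. We may therefore assume $\lambda(G)\le n+1$. If $X$ is smooth, the claim follows from Lemma~\ref{l:inertia} and Theorem~\ref{t:main}.

In general, choose a resolution of singularities $X'\to X_{\mathrm{red}}$ \cite{Tem}. The monodromy groups over the components of $X'$ are subgroups of $G$, so by the smooth case they have boundedly many generators. We conclude by descent along $X'\to X$, as in Lemma~\ref{l:vK}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:reps}]
Covers of degree $m$ are $\pi_1^{(n)}(X)$-sets for $n=\lambda(S_m)$. A finitely generated profinite group has finitely many actions on $m$ points, which proves (1).

A finite $p$-subgroup of $\GL_n$ in characteristic $p$ is unipotent, so it has Frattini length at most $n$. For $L$ over $\Q_p$, a compact subgroup of $\GL_n(L)$ stabilises a lattice. It is therefore an extension of a finite linear group of degree $n$ in characteristic $p$ by a pro-$p$ group. This proves (2).

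For (3), embed $H$ into $\GL_n$. By (2), applied at geometric points, the groups $\pi_1(X)$ and $\pi_1^{(n)}(X)$ have the same $v$-sheaf of continuous $H$-representations. For a finitely generated profinite group, this sheaf is a semi-normal rigid space \cite[\S8.6]{Heu}. This is the only use of algebraicity in the construction of \cite[\S8.7]{Heu}.
\end{proof}

\appendix
\section{From counting homomorphisms to generators}
Let $L$ be a finite group with a unique minimal normal subgroup $N$, and assume that $N$ is non-abelian. Let $m\ge2$. If $L/N$ is generated by $m$ elements, then so is $L$ \cite{LM}. Moreover, at least half of the lifts to $L$ of any generating $m$-tuple of $L/N$ then generate $L$. This is the main theorem of \cite{DL}, combined with Gasch\"utz's lemma that the number of generating lifts does not depend on the tuple.

\begin{Proposition}\label{p:group}
Let $\Pi$ be a profinite group and let $c\ge1$ be an integer such that $|\Hom(\Pi,G)|\le|G|^c$ for all finite groups $G$. Then $\Pi$ is generated by $c+1$ elements.
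\end{Proposition}
\begin{proof}
Let $G\ne1$ be a finite quotient of $\Pi$, and let $N$ be a minimal normal subgroup. Let $k$ be the number of lifts of $\Pi\to G/N$ to $G$. The hypothesis for the $j$-fold fibre power of $G$ over $G/N$ gives $k^j\le|G/N|^c|N|^{jc}$. Letting $j\to\infty$, we find $k\le|N|^c$. In particular, $N$ has at most $|N|^c$ complements in $G$.

By induction, $G/N$ has a generating $(c+1)$-tuple. This tuple has $|N|^{c+1}$ lifts, and at most $|N|^c$ of them lie in a complement. Let $H$ be the subgroup generated by a lift. If $H\cap N$ is normal in $G$, then $H$ is a complement or $H=G$.

If $N$ is abelian, $H\cap N$ is always normal, so some lift generates $G$. Otherwise put $L=G/C_G(N)$, whose unique minimal normal subgroup is $N$. At least $|N|^{c+1}/2>|N|^c$ lifts generate $L$, and for these $H\cap N$ is normal in $G$. So again some lift generates $G$.
\end{proof}

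\end{document}
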